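\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath,times,enumerate}
\usepackage[paper=a4paper,margin=2.5cm]{geometry}

\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\EE{\mathbb E}
\def\Tr{\mathrm{Tr}}
\def\Cov{\mathrm{Cov}}
\def\Var{\mathrm{Var}}
\def\KL{\mathrm{KL}}
\def\Id{\mathrm{Id}}
\def\eps{\varepsilon}
\def\BB{\mathcal B}
\def\KK{\mathcal K}
\def\UU{\mathcal U}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{\Large Exactness of dynamical mean-field theory in infinite dimensions through entropy-efficient decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
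Dynamical mean-field theory (DMFT) rests on the prediction that lattice fermions with hopping of order $d^{-1/2}$ are described exactly, as the dimension $d$ tends to infinity, by one interacting site in a self-consistent bath. We prove this at every positive temperature and every coupling, for the attractive Hubbard model at any chemical potential and for the repulsive model at half filling. The free energy converges to the DMFT value. For the time-sliced model with an arbitrarily small symmetry-breaking field, the DMFT equations have a unique solution, and it gives the limit of the Green's function uniformly in momentum. The main step is a general result: for a class of local interactions with positive determinantal weights, the logarithm of the partition function is asymptotic to the maximum of the DMFT functional over site-dependent solutions. It is proved by decomposing the law of the auxiliary field, at a small cost in entropy, into components on which every cavity field is nearly constant.
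\end{abstract}

\section{Introduction}

Consider electrons on the torus $\Lambda=(\ZZ/N\ZZ)^d$ which hop between neighbouring sites with amplitude $(2d)^{-1/2}$ and interact when they occupy the same site. This paper addresses the following question. Is it true that, as $d\to\infty$,
\begin{enumerate}[(i)]
\item the interaction enters the Green's function only through a self-energy which is local in space, and
\item this self-energy, as well as the free energy, is determined by a single interacting site coupled to a self-consistent Gaussian bath?
\end{enumerate}
A positive answer was proposed in \cite{MV89,MH89,GK92,J92}. It is the foundation of dynamical mean-field theory, a standard computational method for strongly correlated materials \cite{GKKR96}. The known derivations inspect a perturbation series or a cavity expansion term by term. To our knowledge, there has been no rigorous proof for the Hubbard model at arbitrary coupling and temperature.

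Our starting point is a decomposition theorem of Eldan, of which we state a special case.

\begin{theorem}[\cite{E18}]\label{thm:eldan}
For every probability measure $\mu$ on $\{\pm1\}^m$ and every $t>0$, one can write $\mu$ as the average of a random measure $\mu_t$ whose expected entropy is smaller than that of $\mu$ by at most $tm$, and which satisfies $\EE\,\Cov(\mu_t)\preceq \Id/t$.
\end{theorem}

In \cite{E18} this is used to justify the mean-field approximation for classical spins with a quadratic Hamiltonian. We apply the same decomposition to the auxiliary field which represents the interaction between electrons. The Hamiltonian is then a log-determinant, so we must control the fluctuations of many-body quantities. The resulting theorems have the following features.
\begin{itemize}
\item Neither the coupling nor the inverse temperature is assumed to be small.
\item The general theorem allows for broken symmetry and for several solutions of the DMFT equations, and it says which solution gives the free energy.
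\item For the Hubbard model we prove that the solution is unique. Homogeneity in space and time, which is usually an ansatz, then follows.
\end{itemize}

We begin with some notation. For a complex square matrix $B$ put $\re B=(B+B^*)/2$, and call $B$ \emph{accretive} if $\re B\succeq0$. If $\re B\succeq\eta>0$, then $\|B^{-1}\|\le1/\eta$, and $\det B>0$ when $B$ is real. All matrix norms are operator norms.

Let $N\ge3$, let $n=|\Lambda|$, and let $T$ be the adjacency matrix of $\Lambda$ divided by $\sqrt{2d}$. Fix an inverse temperature $\beta>0$, a chemical potential $\kappa\in\RR$ and a number $L$ of time slices, and put $\Delta=\beta/L$. Let $S$ be the antiperiodic shift on $\RR^L$, so that $Se_\tau=e_{\tau+1}$ for $\tau<L$ and $Se_L=-e_1$. Free electrons are described by
$$
M(e)=\Id-\exp(-\Delta(e+\kappa))\,S,\qquad
a(e)=\begin{pmatrix}0&-M(e)\\ M(e)^{\mathsf T}&0\end{pmatrix},\qquad A=a(T).
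$$
Thus $A$ is a real antisymmetric $n\times n$ array of $2L\times2L$ blocks.

A \emph{local interaction} consists of a probability measure $p$ of full support on some cube $\{\pm1\}^\ell$, and of real $2L\times 2L$ matrices $V(s)$, $s\in\{\pm1\}^\ell$, satisfying $\re V(s)\succeq\eta$ for some $\eta>0$. For $X\in(\{\pm1\}^\ell)^\Lambda$, let $V_X$ be the block-diagonal matrix with blocks $V(X_i)$. The partition function, the law of the auxiliary field and the Green's function are
$$
\mathcal Z=\sum_X p^{\otimes n}(X)\det(A+V_X),\qquad
\mu(X)=\frac{p^{\otimes n}(X)\det(A+V_X)}{\mathcal Z},\qquad
\mathcal G=\EE_\mu(A+V_X)^{-1}.
$$
This is the usual auxiliary-field form of a time-sliced fermion model \cite{BSS81}. The blocks of $\mathcal G$ contain the normal and the anomalous two-point functions.

A single site in a bath is described by a real accretive $2L\times2L$ matrix $B$, the inverse Weiss field. Its partition function, Green's function and self-energy are
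\begin{equation}\label{eq:imp}
\begin{gathered}
z(B)=\sum_s p(s)\det(B+V(s)),\qquad \nu_B(s)=\frac{p(s)\det(B+V(s))}{z(B)},\\
g(B)=\sum_s\nu_B(s)(B+V(s))^{-1},\qquad \sigma(B)=g(B)^{-1}-B.
\end{gathered}
\end{equation}
The \emph{DMFT equations} for a family $B=(B_i)_{i\in\Lambda}$ of real accretive matrices are
\begin{equation}\label{eq:dmft}
\Sigma_i=\sigma(B_i),\qquad \big[(A+\Sigma)^{-1}\big]_{ii}=(B_i+\Sigma_i)^{-1},\qquad i\in\Lambda,
\end{equation}
where $\Sigma$ is block-diagonal with blocks $\Sigma_i$. The \emph{DMFT functional} is
$$
\Omega(B)=\log\det(A+\Sigma)+\sum_i\big(\log z(B_i)-\log\det(B_i+\Sigma_i)\big).
$$

\begin{theorem}[Main theorem]\label{thm:main}
For every local interaction, the equations \eqref{eq:dmft} have a solution. As $d\to\infty$, uniformly in $N\ge3$,
$$
\log\mathcal Z=\max\{\Omega(B):\ B\text{ solves \eqref{eq:dmft}}\}+o(n).
$$
\end{theorem}

\noindent\textbf{Related work.}
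The scaling $d^{-1/2}$ is due to Metzner and Vollhardt \cite{MV89}, and the locality of the self-energy was obtained diagrammatically there and by M\"uller-Hartmann \cite{MH89}. The reduction to one site was found by Brandt and Mielsch \cite{BM89} for the Falicov--Kimball model, and by Georges and Kotliar \cite{GK92} and Jarrell \cite{J92} for the Hubbard model. Time-sliced impurity problems such as \eqref{eq:imp} go back to Hirsch and Fye \cite{HF86}, and site-dependent equations such as \eqref{eq:dmft} appear in \cite{PN99}. Jani\v s \cite{Ja91} related these theories to the coherent potential approximation for random media. That relation guides Section \ref{sec:proof}.

On the mathematical side, Canc\`es, Kirsch and Perrin-Roussel \cite{CKP24} study the DMFT equations themselves, with an approximate impurity solver. Product states are known to be asymptotically optimal on graphs of large degree when each coupling is of the order of the inverse degree; see \cite{BH16} for spins and \cite{N26} for fermions. That regime is different from ours. Here the kinetic energy per site is of order one, while it vanishes in every even product state.

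The observation that a Gibbs measure is close to a product once its local fields are nearly constant belongs to the theory of low-complexity measures \cite{CD16,Au19}. In Section \ref{sec:hub} we use a Lee--Yang argument in the tradition of \cite{HL72,LS81}, the passage from zero-free sectors to covariance bounds of \cite{AASV21}, and the conservation of variance along a localization from \cite{CE22}. The use of the Earle--Hamilton theorem for matrix self-consistency equations follows \cite{HRS07}.

\subsection{Application: the Hubbard model}

Let $c_{i\alpha}$, $\alpha\in\{\uparrow,\downarrow\}$, be fermionic annihilation operators, and put $\hat n_{i\alpha}=c_{i\alpha}^*c_{i\alpha}$ and $h=-T-\kappa$. For $U>0$, the attractive Hubbard Hamiltonian is
$$
H=H_0-U\sum_i\hat n_{i\uparrow}\hat n_{i\downarrow},\qquad H_0=\sum_{i,j,\alpha}h_{ij}c^*_{i\alpha}c_{j\alpha}.
$$
Given $0<\eps\le1$ and a large $L$, we represent it by the following local interaction. Take $\ell=L$, let the coordinates of $s$ be independent under $p$, and set
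\begin{equation}\label{eq:hubint}
\begin{gathered}
p(s_\tau=+1)=\eps^2U\Delta,\qquad v_+=1/\eps,\qquad v_-=\eta=\eps\Delta,\\
V(s)=D(s)\oplus D(s),\qquad D(s)=\mathrm{diag}(v_{s_1},\dots,v_{s_L}).
\end{gathered}
\end{equation}
We will see that this is a Trotter discretization of $H$ with an added pairing field of size $O(\eps)$. Let $\gamma$ denote the standard Gaussian measure on $\RR$.

\begin{theorem}\label{thm:hub}
Let $\beta,U>0$ and $\kappa\in\RR$. There are $L_0$ and $C$, depending only on $\beta,U,\kappa$, such that the following holds for the interaction \eqref{eq:hubint}, for all $L\ge L_0$ and $0<\eps\le1$.
\begin{enumerate}
\item The single-site equations
\begin{equation}\label{eq:single}
\Sigma=\sigma(B),\qquad (B+\Sigma)^{-1}=\int(a(e)+\Sigma)^{-1}\,d\gamma(e)
\end{equation}
have exactly one solution with $B$ real and accretive. It commutes with the time shift $S\oplus S$.
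\item The self-energy is asymptotically local: uniformly in $N\ge3$,
$$
\lim_{d\to\infty}\big\|\mathcal G-(A+\Id_n\otimes\Sigma)^{-1}\big\|=0.
$$
\item The limit $\mathcal P(\beta,U,\kappa)=\lim_{d\to\infty}\frac1n\log\Tr\,e^{-\beta H}$ exists, uniformly in $N\ge3$, and
$$
\Big|\mathcal P(\beta,U,\kappa)-2\beta\kappa-\int\log\det(a(e)+\Sigma)\,d\gamma(e)-\log\frac{z(B)}{\det(B+\Sigma)}\Big|\le C\Big(\eps+\frac1L\Big).
$$
\end{enumerate}
\end{theorem}

Part 3 concerns the original quantum model, without time slicing or pairing field. It identifies the pressure as the limit of the DMFT values when $L\to\infty$ and $\eps\to0$, in any order.

For even $N$, the unitary substitution $c_{i\downarrow}\mapsto(-1)^{i_1+\dots+i_d}c^*_{i\downarrow}$ preserves the hopping term and replaces $\hat n_{i\downarrow}$ by $1-\hat n_{i\downarrow}$. This gives the repulsive case, in which the pairing field becomes a staggered magnetic field.

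\begin{corollary}
Let $U>0$ and $b\in\RR$, and consider the half-filled repulsive model
$$
H_{\rm rep}=-\sum_{i,j,\alpha}T_{ij}c^*_{i\alpha}c_{j\alpha}+U\sum_i(\hat n_{i\uparrow}-\tfrac12)(\hat n_{i\downarrow}-\tfrac12)-b\sum_i(\hat n_{i\uparrow}-\hat n_{i\downarrow}).
$$
Then, uniformly in even $N\ge4$,
$$
\lim_{d\to\infty}\tfrac1n\log\Tr\,e^{-\beta H_{\rm rep}}=\mathcal P(\beta,U,b-U/2)-\beta(b-U/4).
$$
\end{corollary}

\begin{remark}
The repulsive model away from half filling is not covered, because its auxiliary-field weights need not be positive. We also work with the DMFT equations in time-sliced form, and pass to continuous time only in the free energy.
\end{remark}

\begin{example}\emph{The Falicov--Kimball model.}
Take $\ell=1$, $\alpha_s=e^{-\Delta Us}-1$ and
$V(s)=\left(\begin{smallmatrix}\eta&-\alpha_s\\ \alpha_s&\eta\end{smallmatrix}\right)\otimes\Id_L$.
As $\eta\to0$, this describes time-sliced electrons in the potential $UX_i$ created by classical spins. This model can exhibit chessboard order \cite{KL86}, which is the kind of behaviour for which Theorem \ref{thm:main} allows site-dependent solutions.
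\end{example}

\section{Preliminaries and the decomposition}\label{sec:prelim}

Unless stated otherwise, constants may depend on $\beta,\kappa,L$ and the local interaction, but not on $d$, $N$ or the site. The notation $o(1)$ refers to $d\to\infty$ and is uniform in $N$ and in the site.

The matrix $e^{rT}$ is the $d$-th tensor power of the exponential of $r/\sqrt{2d}$ times the adjacency matrix of the $N$-cycle. By Hoeffding's lemma, the diagonal entries of this factor are at most $e^{r^2/d}$. For $r\ge0$, its other entries are nonnegative, and are bounded both by the diagonal ones and by $e^{r\sqrt{2/d}}-1$. Hence
\begin{equation}\label{eq:walk}
(e^{rT})_{ii}\le e^{r^2}\quad(r\in\RR),\qquad \max_{j\ne i}\,(e^{rT})_{ij}=o(1)\quad(r\ge0).
\end{equation}
The spectral distribution $\rho_d$ of $T$ has mean zero and variance one. It converges to $\gamma$, uniformly in $N$, by the central limit theorem.

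A \emph{potential} is a complex block-diagonal matrix $W$ whose blocks satisfy $\re W_j\succeq\eta$. Writing $\hat\imath=\Lambda\setminus\{i\}$, define the \emph{cavity field}
$$
\BB_i(W)=A_{ii}-A_{i\hat\imath}\big((A+W)_{\hat\imath\hat\imath}\big)^{-1}A_{\hat\imath i}.
$$
It does not depend on $W_i$. With $G=(A+W)^{-1}$, the Schur complement formulas give
\begin{equation}\label{eq:schur}
G_{ii}=(\BB_i(W)+W_i)^{-1},\qquad \det(A+W)=\det(\BB_i(W)+W_i)\,\det(A+W)_{\hat\imath\hat\imath}.
\end{equation}
They also show that the block row $(\BB_i(W)+W_i)G_{i\,\cdot}$ does not depend on $W_i$. By \eqref{eq:schur}, the second equation in \eqref{eq:dmft} says that $B=\BB(\Sigma)$. Moreover, under $\mu$, the conditional law of $X_i$ given the other sites is $\nu_B$ with $B=\BB_i(V_X)$.

Being a Schur complement of an accretive matrix, $\BB_i(W)$ is accretive. The squared norm of a block row or column of $A$ is at most $\int\|a\|^2d\rho_d$, which is bounded by \eqref{eq:walk}. Therefore $\|\BB_i(W)\|\le K_0$ for a constant $K_0$. In other words, $\BB$ takes values in the convex set
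$$
\KK=\{(B_i)_{i\in\Lambda}:\ \re B_i\succeq0,\ \|B_i\|\le K_0\}.
$$
We use the norm $\max_i\|B_i\|$ on such families, and write $\UU$ for the open $\eta/2$-neighbourhood of $\KK$.

The next lemma is the main place where the high dimension enters.

\begin{lemma}\label{lem:few}
Fix $K\ge\eta$ and $\delta>0$, and put $\lambda=K^2/\eta$. There is an integer $k$ such that for all $d,N,i$ there are matrix-valued functions $f_J$ of $(W_j)_{j\in J}$, indexed by the sets $J\subset\hat\imath$ with $|J|\le k$, which satisfy
$$
\Big\|(\BB_i+\lambda)^{-1}-\sum_Jf_J\Big\|_\infty\le\delta,\qquad
\sum_{J\cap J'\ne\emptyset}\|f_J\|_\infty\|f_{J'}\|_\infty=o(1).
$$
The suprema are over potentials of norm at most $K$.
\end{lemma}

\begin{proof}
Put $Q=(A+\lambda)^{-1}$ and $F_j=\lambda-W_j$. Then $\|Q\|\le1/\lambda$, and $\|F_j\|^2\le\lambda^2-2\lambda\eta+K^2=\lambda^2-\lambda\eta$. Apply \eqref{eq:schur} with $W_i$ replaced by $\lambda$, and expand in a Neumann series:
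$$
(\BB_i(W)+\lambda)^{-1}=\sum_{m\ge0}\ \sum_{j_1,\dots,j_m\ne i}Q_{ij_1}F_{j_1}Q_{j_1j_2}\cdots F_{j_m}Q_{j_mi}.
$$
The sum over $m$ converges at a fixed geometric rate. Truncate it at $m=k$, with error at most $\delta/2$.

We have $Q=\phi(T)$ for $\phi(e)=(a(e)+\lambda)^{-1}$. This function is continuous and has limits at $\pm\infty$, so it is uniformly continuous. Its convolution $\tilde\phi$ with a Fej\'er kernel of bandwidth $r$ is therefore uniformly close to it when $r$ is large. Fix $r$ so that replacing $Q$ by $\tilde Q=\tilde\phi(T)$ changes the truncated sum by at most $\delta/2$. Let $f_J$ be the sum of the resulting terms with $\{j_1,\dots,j_m\}=J$.

The function $\tilde\phi$ is entire, and Bernstein's inequality gives $\|\tilde\phi^{(l)}(0)\|\le r^l/\lambda$. Since $T$ has nonnegative entries, $\|\tilde Q_{jj'}\|\le(e^{rT})_{jj'}/\lambda$. By \eqref{eq:walk}, for every $j\ne i$,
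\begin{gather*}
\sum_J\|f_J\|_\infty\le\frac1\lambda\sum_{m\le k}(e^{(m+1)rT})_{ii}=O(1),\\
\sum_{J\ni j}\|f_J\|_\infty\le\frac1\lambda\sum_{1\le l\le m\le k}(e^{lrT})_{ij}(e^{(m+1-l)rT})_{ji}=o(1).
\end{gather*}
Since $|J|\le k$, these two bounds give the second assertion.
\end{proof}

Write $f=\sum_Jf_J$. As the cavity fields are bounded, any two potentials of norm at most $K$ satisfy
\begin{equation}\label{eq:transfer}
\|\BB_i(W)-\BB_i(W')\|\le(K_0+\lambda)^2\big(2\delta+\|f(W)-f(W')\|\big).
\end{equation}
If the blocks of $W$ are independent, then $f_J$ and $f_{J'}$ are independent for disjoint $J,J'$, so the entries of $f(W)$ have variance $o(1)$. Taking $W'$ to be an independent copy and letting $\delta\to0$, we get
\begin{equation}\label{eq:indep}
\EE\|\BB_i(W)-\EE\BB_i(W)\|^2=o(1),
\end{equation}
uniformly over all laws with independent blocks of norm at most $K$.

We now construct the decomposition. Let $X\sim\mu$, let $\mathsf W_t$ be an independent Brownian motion in $\RR^{\ell n}$, and put $Y_t=tX+\mathsf W_t$. Let $\mu_t$ be the conditional law of $X$ given $Y_t$. Then
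\begin{equation}\label{eq:tilt}
\mu=\EE\mu_t,\qquad \mu_t(x)\propto e^{Y_t\cdot x}\mu(x).
\end{equation}
This is the stochastic localization process behind Theorem \ref{thm:eldan}, in the form described in \cite{EM22}. It solves $d\mu_t(x)=\mu_t(x)(x-\EE_{\mu_t}X)\cdot d\tilde{\mathsf W}_t$ for a Brownian motion $\tilde{\mathsf W}$.

\begin{proposition}\label{prop:dec}
Fix $t>0$, and write $B_i=\BB_i(V_X)$. Then
\begin{enumerate}
\item $\EE\,\KL(\mu_t\|p^{\otimes n})\le\KL(\mu\|p^{\otimes n})+t\ell n/2$.
\item $\EE\,\EE_{\mu_t}\|B_i-\EE_{\mu_t}B_i\|^2=o(1)$.
\item If there is a constant $C$ such that $\Cov(\mu_s)\preceq C\,\Id$ almost surely for all $s\le t$, then also $\EE_\mu\|B_i-\EE_\mu B_i\|^2=o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The difference between the two relative entropies in part 1 is the expected loss of entropy. By the entropy identity in \cite[Section 2]{E18}, it equals $\frac12\int_0^t\EE\,\Tr\,\Cov(\mu_s)\,ds$, and each trace is at most $\ell n$.

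For part 2, regard $f_J$ as a function of at most $k\ell$ coordinates of $X$, and let $\hat f_J$ be its multilinear extension evaluated at $Y_t/t$. Condition on $X$. Then $\hat f_J$ has mean $f_J(V_X)$ and second moment at most $C(t,k)\|f_J\|_\infty^2$, and terms with disjoint index sets are independent. Lemma \ref{lem:few} therefore gives $\EE\|f(V_X)-\sum_J\hat f_J\|^2=o(1)$. Since $\sum_J\hat f_J$ is a function of $Y_t$, each entry of $f(V_X)$ has expected variance $o(1)$ under $\mu_t$. Now apply \eqref{eq:transfer} to two independent samples from $\mu_t$, and let $\delta\to0$.

For part 3, It\^o's isometry gives, for every real function $\varphi$,
$$
\frac d{dt}\EE\,\Var_{\mu_t}(\varphi)=-\EE\,|\Cov_{\mu_t}(\varphi,X)|^2\ge-C\,\EE\,\Var_{\mu_t}(\varphi).
$$
Thus $\Var_\mu(\varphi)\le e^{Ct}\,\EE\,\Var_{\mu_t}(\varphi)$. Apply this to the entries of $B_i$.
\end{proof}

We close this section with two facts about self-consistency equations. For a finitely supported law $\xi$ on matrices $w$ with $\re w\succeq\eta$, put
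$$
\sigma_\xi(B)=\big(\EE_\xi(B+w)^{-1}\big)^{-1}-B.
$$
We identify a law of $s$ with the corresponding law of $V(s)$, so that $\sigma(B)=\sigma_{\nu_B}(B)$.

\begin{lemma}\label{lem:jensen}
On $\{\re B\succ-\eta\}$, the map $\sigma_\xi$ is holomorphic and $\re\sigma_\xi(B)\succeq\eta$. For accretive $B$, the norm of $\sigma_\xi(B)$ is bounded in terms of $\eta$, $\|B\|$ and $\max\|w\|$.
\end{lemma}

\begin{proof}
The matrix $g=\EE_\xi(B+w)^{-1}$ has positive definite real part, so it is invertible. For accretive $B$ we have $\re g\succeq\eta/\max\|B+w\|^2$, which gives the norm bound. For a vector $x$, put $y=(B+w)^{-1}x$ and $\bar y=\EE y=gx$. By Jensen's inequality,
$$
\re\,\bar y^*g^{-1}\bar y=\EE\,\re\,y^*(B+w)y\ge\EE\,y^*(\re B+\eta)y\ge\bar y^*(\re B+\eta)\bar y.\qedhere
$$
\end{proof}

The second fact is the Earle--Hamilton theorem \cite{EH70}. We recall the proof because we need constants that do not depend on the dimension.

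\begin{lemma}\label{lem:eh}
Let $\KK$ be a closed convex set of diameter at most $R$ in a finite-dimensional complex normed space, let $\UU$ be its open $r$-neighbourhood, and let $\Phi:\UU\to\KK$ be holomorphic. Then $\Phi$ has a unique fixed point $B^\star$, the map $\Id-D\Phi(B^\star)$ is invertible, and
$$
\|B-B^\star\|\le C(r,R)\,\|B-\Phi(B)\|,\qquad B\in\KK.
$$
\end{lemma}

\begin{proof}
Let $|y|_x$ be the supremum of $|D\varphi(x)y|$ over holomorphic maps $\varphi$ from $\UU$ to the unit disc. For $x\in\KK$, linear functionals and Cauchy's estimate give $\|y\|/(R+r)\le|y|_x\le\|y\|/r$. Holomorphic self-maps of $\UU$ do not increase this metric. Applying this to $\Phi+\frac r{2R}(\Phi-\Phi(x))$ shows that $D\Phi(x)$ contracts it by the factor $q=(1+r/2R)^{-1}$. Hence the $k$-th iterate of $\Phi$ has derivative of norm at most $(1+R/r)q^k$ on the convex set $\KK$. All three claims follow by summing a geometric series.
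\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first reduce $\log\mathcal Z$ to a variational problem over product measures, and then evaluate the log-determinant under a product measure. Put $F(X)=\log\det(A+V_X)$.

\begin{lemma}\label{lem:mf}
With the maximum taken over product measures $\xi=\bigotimes_{i\in\Lambda}\xi_i$,
$$
\log\mathcal Z=\max_\xi\big\{\EE_\xi F-\KL(\xi\|p^{\otimes n})\big\}+o(n).
$$
\end{lemma}

\begin{proof}
By the Gibbs variational principle, the maximum is at most $\log\mathcal Z$. For the converse, note that $\log\det$ is Lipschitz on the convex set of real $2L\times2L$ matrices with real part at least $\eta$. By \eqref{eq:schur}, changing one site therefore changes $F$ by at most a constant.

Fix $t>0$, and let $\xi^t$ be the product of the site marginals of $\mu_t$. Under $\mu_t$, the conditional law of $X_i$ given the other sites is proportional to $p(s)e^{(Y_t)_i\cdot s}\det(B_i+V(s))$. Replacing $B_i$ by $\EE_{\mu_t}B_i$ gives a law which does not depend on the other sites, and changes the log-probabilities by at most $C\|B_i-\EE_{\mu_t}B_i\|$. With $I$ denoting mutual information, the chain rule gives
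$$
\KL(\mu_t\|\xi^t)\le\sum_iI_{\mu_t}(X_i;X_{\hat\imath})\le C\sum_i\EE_{\mu_t}\|B_i-\EE_{\mu_t}B_i\|.
$$
By part 2 of Proposition \ref{prop:dec}, the right-hand side has expectation $o(n)$. Marton's transport inequality \cite{Ma86} bounds the Hamming transport distance between $\mu_t$ and $\xi^t$ by $\sqrt{n\,\KL(\mu_t\|\xi^t)/2}$. Hence $\EE|\EE_{\mu_t}F-\EE_{\xi^t}F|=o(n)$.

We also have $\KL(\mu_t\|p^{\otimes n})\ge\KL(\xi^t\|p^{\otimes n})$. Part 1 of the proposition now yields
$$
\log\mathcal Z=\EE_\mu F-\KL(\mu\|p^{\otimes n})\le\EE\big[\EE_{\xi^t}F-\KL(\xi^t\|p^{\otimes n})\big]+t\ell n/2+o(n).
$$
Let $d\to\infty$ and then $t\to0$.
\end{proof}

The next lemma shows that concentration of the cavity fields forces the self-energy to be local. Case (b) will be used in Section \ref{sec:hub}.

\begin{lemma}\label{lem:dyson}
Let $W$ be a random real potential of norm at most $K$, taking finitely many values. Put $B_i=\BB_i(W)$, $\bar B_i=\EE B_i$ and $\delta^2=\max_i\EE\|B_i-\bar B_i\|^2$. Suppose that either
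\begin{enumerate}[(a)]
\item the $W_i$ are independent with laws $\xi_i$, and $\bar\Sigma_i=\sigma_{\xi_i}(\bar B_i)$; or
\item $W=V_X$ with $X\sim\mu$, and $\bar\Sigma_i=\sigma(\bar B_i)$.
\end{enumerate}
Then $\|\EE(A+W)^{-1}-(A+\bar\Sigma)^{-1}\|\le C(K)\delta$ and $\|\bar B-\BB(\bar\Sigma)\|\le C(K)\delta$.
\end{lemma}

\begin{proof}
In both cases, the conditional law of $W_i$ given the other blocks is a function of $B_i$ which is Lipschitz in total variation. Hence
$$
\Psi_i:=\EE\big[(W_i-\bar\Sigma_i)(B_i+W_i)^{-1}\,\big|\,W_{\hat\imath}\big]
=\Id-(B_i+\bar\Sigma_i)\,\EE\big[(B_i+W_i)^{-1}\,\big|\,W_{\hat\imath}\big]
$$
is a Lipschitz function of $B_i$. It vanishes at $\bar B_i$, by the definition of $\bar\Sigma_i$. So $\EE\|\Psi_i\|^2\le C\delta^2$.

Let $G=(A+W)^{-1}$, and let $R$ be the matrix with block rows $(B_i+W_i)G_{i\,\cdot}$. Its norm is bounded, and its $i$-th block row is a function of $W_{\hat\imath}$. With $\Psi$ the block-diagonal matrix of the $\Psi_i$, conditioning row by row gives
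$$
\Id-(A+\bar\Sigma)\,\EE G=\EE[(W-\bar\Sigma)G]=\EE[\Psi R].
$$
For unit vectors $x,y$,
$$
|x^*\EE[\Psi R]y|\le C\,\EE|\Psi^*x|\le C\Big(\sum_i|x_i|^2\,\EE\|\Psi_i\|^2\Big)^{1/2}\le C\delta.
$$
Since $\|(A+\bar\Sigma)^{-1}\|\le1/\eta$, the first bound follows.

Now compare diagonal blocks, using \eqref{eq:schur}. The block $\EE G_{ii}=\EE(B_i+W_i)^{-1}$ is within $C\delta$ of $(\bar B_i+\bar\Sigma_i)^{-1}$. By the first bound, it is also within $C\delta$ of $(\BB_i(\bar\Sigma)+\bar\Sigma_i)^{-1}$. The two matrices being inverted are bounded, so they differ by at most $C\delta$.
\end{proof}

Let $\xi$ be a product measure. By Lemma \ref{lem:jensen}, the map $\Phi_\xi(B)=\BB\big((\sigma_{\xi_i}(B_i))_i\big)$ is holomorphic from $\UU$ to $\KK$. Let $B$ be its unique fixed point, and put $\Sigma_i=\sigma_{\xi_i}(B_i)$. These matrices are real, because $\Phi_\xi$ commutes with complex conjugation. They are characterized by
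\begin{equation}\label{eq:cpa}
\EE_{\xi_i}(B_i+V)^{-1}=(B_i+\Sigma_i)^{-1}=[(A+\Sigma)^{-1}]_{ii}.
\end{equation}
Define
\begin{equation}\label{eq:D}
\mathcal D(\xi)=\log\det(A+\Sigma)+\sum_i\big(\EE_{\xi_i}\log\det(B_i+V)-\log\det(B_i+\Sigma_i)\big).
\end{equation}

\begin{lemma}\label{lem:cpa}
Uniformly over product measures $\xi$, we have $\EE_\xi F=\mathcal D(\xi)+o(n)$.
\end{lemma}

\begin{proof}
For $u\in[0,1]$, let $W^u$ have independent blocks with laws $\xi_i^u=u\xi_i+(1-u)\delta_{\Sigma_i}$. These potentials are uniformly bounded, by Lemma \ref{lem:jensen}. Equations \eqref{eq:cpa} still hold with $\xi^u$ in place of $\xi$, so $B$ is also the fixed point of $\Phi_{\xi^u}$.

By \eqref{eq:indep} and Lemma \ref{lem:dyson}(a), the family $\EE\BB(W^u)$ is fixed by $\Phi_{\xi^u}$ up to an error $o(1)$. Lemma \ref{lem:eh} and \eqref{eq:indep} then give $\EE\|\BB_i(W^u)-B_i\|=o(1)$, uniformly in $u$ and $\xi$.

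Differentiating the product measure and using \eqref{eq:schur},
$$
\frac d{du}\EE\log\det(A+W^u)=\sum_i\sum_s\xi_i(s)\,\EE\log\frac{\det(\BB_i(W^u)+V(s))}{\det(\BB_i(W^u)+\Sigma_i)}.
$$
Replacing $\BB_i(W^u)$ by $B_i$ costs $o(n)$ and gives the sum in \eqref{eq:D}. Integrate over $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\mathcal F(\xi)=\mathcal D(\xi)-\KL(\xi\|p^{\otimes n})$. Lemmas \ref{lem:mf} and \ref{lem:cpa} give $\log\mathcal Z=\sup_\xi\mathcal F(\xi)+o(n)$.

If $B$ solves \eqref{eq:dmft}, then it is the fixed point of $\Phi_\xi$ for $\xi=\bigotimes\nu_{B_i}$. Since $\EE_{\nu_{B_i}}\log\det(B_i+V)-\KL(\nu_{B_i}\|p)=\log z(B_i)$, we get $\Omega(B)=\mathcal F(\xi)$. It remains to show that $\mathcal F$ has a maximizer of this form.

By Lemma \ref{lem:eh} and the implicit function theorem, $(B,\Sigma)$ depends smoothly on $\xi$, up to the boundary of the product of simplices. So $\mathcal F$ attains its maximum. It does so in the interior, since the entropy has infinite slope at the boundary. Equations \eqref{eq:cpa} say that the right-hand side of \eqref{eq:D} is stationary in both $B$ and $\Sigma$. Therefore $\partial\mathcal D/\partial\xi_i(s)=\log\det(B_i+V(s))$. The first-order condition at the maximizer is thus $\xi_i=\nu_{B_i}$, and \eqref{eq:cpa} becomes \eqref{eq:dmft}.
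\end{proof}

\section{The Hubbard model}\label{sec:hub}

We now prove Theorem \ref{thm:hub}. From here on, the interaction is \eqref{eq:hubint}. Our first task is to relate it to $H$, with an error that does not grow with $d$.

\begin{lemma}\label{lem:trotter}
There are $L_0$ and $C$, depending only on $\beta,U,\kappa$, such that for $L\ge L_0$,
$$
\big|\log\Tr\,e^{-\beta H}-2\beta\kappa n-\log\mathcal Z\big|\le Cn(\eps+1/L).
$$
\end{lemma}

\begin{proof}
Constants in this proof depend only on $\beta,U,\kappa$. Let $P_i=c_{i\downarrow}c_{i\uparrow}$, so that $P_i^*P_i=\hat n_{i\uparrow}\hat n_{i\downarrow}$. With $v$ distributed as $v_{s_1}$, put
$$
b_i=\EE\,(1+vP_i^*)(1+vP_i)=1+(\EE v)(P_i+P_i^*)+(\EE v^2)P_i^*P_i.
$$
We have $\EE v\le(1+U)\eps\Delta$ and $|\EE v^2-U\Delta|\le\Delta^2$. For large $L$, it follows that $b_i=e^{-\Delta w_i}$, where $w_i$ is an even self-adjoint operator on site $i$ and $\|w_i+UP_i^*P_i\|\le C(\eps+\Delta)$. Put $H_1=\sum_iw_i$ and $H'=H_0+H_1$. Then $\|H'-H\|\le Cn(\eps+\Delta)$. So it is enough to show that $Z_L:=\Tr(e^{-\Delta H_0}e^{-\Delta H_1})^L$ satisfies
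\begin{equation}\label{eq:two}
Z_L=e^{2\beta\kappa n}\mathcal Z,\qquad \Tr\,e^{-\beta H'}\le Z_L\le e^{Cn\Delta}\,\Tr\,e^{-\beta H'}.
\end{equation}

For the identity, use an independent variable $v_x$ at each space-time point $x$, and let $D=\mathrm{diag}(v_x)$. Write $M=M(T)$. Since $S^L=-\Id$,
$$
\Gamma:=M^{-1}=\sum_{k=0}^{L-1}\frac{e^{k\Delta h}}{1+e^{\beta h}}\otimes S^k.
$$
This is the free time-ordered two-point function $\Gamma_{xy}=\langle c_x^*c_y\rangle$ of one spin species, with creation operators placed on the left at equal times.

Expand the product of the factors $(1+v_xP_x^*)(1+v_xP_x)$. A term is specified by the sets $I,J$ of points at which $P^*$ and $P$ are chosen, and it vanishes unless $|I|=|J|=k$ for some $k$. Separating the two spin species produces the sign $(-1)^{k+\binom{2k}2}=1$. By Wick's theorem, the free expectation of the term is therefore $(\det\Gamma_{IJ})^2\prod_Iv_x\prod_Jv_y$. By the Cauchy--Binet formula and a Schur complement, these terms sum to
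$$
\det(\Id+D\Gamma D\Gamma^{\mathsf T})=(\det M)^{-2}\det\begin{pmatrix}D&-M\\ M^{\mathsf T}&D\end{pmatrix}.
$$
The last determinant is $\det(A+V_X)$. Finally, $\det M=\det(1+e^{\beta h})$, so $\Tr\,e^{-\beta H_0}=e^{2\beta\kappa n}(\det M)^2$. Averaging over the $v_x$ proves the identity.

The lower bound in \eqref{eq:two} is the Golden--Thompson inequality in the form $\Tr\,e^{E+E'}\le\Tr(e^{E/L}e^{E'/L})^L$, valid for self-adjoint $E,E'$ \cite{Ar90}. For the upper bound, note that $\Theta(u)=e^{-uH_0}e^{-uH_1}$ solves
$$
\Theta'=-\Theta\,(H'+R(u)),\qquad R(u)=e^{uH_1}H_0e^{-uH_1}-H_0.
$$
Expand $\Theta(\Delta)^L$ in a Dyson series around $H'$. H\"older's inequality for traces gives
$$
Z_L\le\exp\Big(\beta\max_{0\le u\le\Delta}\|R(u)\|\Big)\,\Tr\,e^{-\beta H'}.
$$

Conjugation by $e^{uH_1}$ changes each $c_{i\alpha}$ and $c^*_{i\alpha}$ by an odd operator on site $i$, of norm at most $C\Delta$. If $O_j$ is an odd operator on site $j$ for each $j$, then
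$$
\Big\|\sum_jh_{ij}O_j\Big\|\le2\sqrt{1+\kappa^2}\,\max_j\|O_j\|.
$$
Indeed, the $O_j$ anticommute, so for self-adjoint $O_j$ the square of the sum is $\sum_jh_{ij}^2O_j^2$. The general case follows by taking real and imaginary parts. Summing over $i$ gives $\|R(u)\|\le Cn\Delta$.
\end{proof}

What distinguishes the Hubbard interaction is the following Lee--Yang property. It applies both to one site and to the whole lattice. We index the coordinates of $X$ by space-time points $x$.

\begin{lemma}\label{lem:ly}
For every $r<\eta$ there is $\theta<\pi/2$ with the following property. Let $E$ be a complex matrix with $\re E\succeq-r$, and let $\zeta_x$ be complex numbers with $|\im\zeta_x|<\pi/2-\theta$. Then
$$
\sum_Xe^{\zeta\cdot X}\det(E+V_X)\ne0.
$$
Moreover, if $\zeta_x=0$, the two partial sums over $X_x=1$ and over $X_x=-1$ are nonzero, and their ratio has argument in $[-2\theta,2\theta]$.
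\end{lemma}

\begin{proof}
Let $\theta$ be the largest angle that the segment $[v_-,v_+]$ subtends at a point with real part at most $r$. Since $r<v_-$, we have $\theta<\pi/2$.

Replace each value $v_{X_x}$ by a complex variable $v_x$. The determinant becomes a polynomial of degree at most two in each variable. It has no zeros when all $\re v_x>r$, because the matrix then has positive definite real part.

Consider any polynomial with these two properties. Fix all variables but one in this half-plane, and call the resulting function $q(v)$. It has at most two roots, each with real part at most $r$. Hence $|\arg(q(v_+)/q(v_-))|\le2\theta$, and $e^{\zeta_x}q(v_+)+e^{-\zeta_x}q(v_-)\ne0$. Summing over one coordinate of $X$ thus preserves both properties in the remaining variables. Both claims follow by induction, where for the second we leave $x$ to the last step.
\end{proof}

In particular, $z(B)\ne0$ for complex $B$ with $\re B\succ-\eta$. So \eqref{eq:imp} defines $g$ holomorphically on this domain. The weights $\nu_B$ are now complex and Jensen's inequality is unavailable, but the conclusion of Lemma \ref{lem:jensen} survives.

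\begin{lemma}\label{lem:causal}
On $\{\re B\succ-\eta\}$, the map $\sigma$ is holomorphic and $\re\sigma(B)\succeq\eta$.
\end{lemma}

\begin{proof}
Let $R=\re B+\eta\succ0$ and $g=g(B)$. Take vectors $x,y$ with $|x||y|<1$, and put
$$
E=\frac{2R^{1/2}xy^*R^{1/2}}{1-y^*x}.
$$
Then $R+E=R^{1/2}(\Id+xy^*)(\Id-xy^*)^{-1}R^{1/2}$ has positive definite real part, so $z(B+E)\ne0$. Since $E$ has rank at most one,
$$
\frac{z(B+E)}{z(B)}=1+\Tr(gE)=\frac{1+y^*(2R^{1/2}gR^{1/2}-\Id)x}{1-y^*x}.
$$
This is nonzero for all such $x,y$, which forces $\|2R^{1/2}gR^{1/2}-\Id\|\le1$. Equivalently, $\re g\succeq g^*Rg$.

For $x\ne0$, the function $B\mapsto\re\,x^*g(B)x$ is therefore nonnegative. It is pluriharmonic, and it is positive at real accretive $B$. By the minimum principle it is positive everywhere. So $g$ is invertible, and $\re g^{-1}\succeq R$, which is the claim.
\end{proof}

\begin{lemma}\label{lem:cov}
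There is a constant $C$ such that every probability measure $\tilde\mu(X)\propto e^{y\cdot X}\mu(X)$, with $y$ real, satisfies $\Cov(\tilde\mu)\preceq C\,\Id$.
\end{lemma}

\begin{proof}
As $p$ is a product measure, $\tilde\mu(X)\propto e^{y'\cdot X}\det(A+V_X)$ for some real $y'$. Fix $x$, and fix signs $\omega_{x'}$ for $x'\ne x$. Let $\varphi(\zeta)$ be the principal logarithm of the ratio in Lemma \ref{lem:ly}, with $E=A$, $r=0$ and $\zeta_{x'}=y'_{x'}+\zeta\omega_{x'}$. It is holomorphic on $|\im\zeta|<\pi/2-\theta$, and $|\im\varphi|\le2\theta$ there. The gradient estimate for bounded harmonic functions gives $|\varphi'(0)|\le C$. On the other hand,
$$
\varphi'(0)=\sum_{x'\ne x}\omega_{x'}\frac{\Cov_{\tilde\mu}(X_x,X_{x'})}{2\tilde\mu(X_x=1)\,\tilde\mu(X_x=-1)}.
$$
Since the signs are arbitrary, the absolute row sums of $\Cov(\tilde\mu)$ are bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hub}]
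By Lemma \ref{lem:causal}, the map $\Phi(B)=\BB\big((\sigma(B_i))_i\big)$ is holomorphic from $\UU$ to $\KK$. By Lemma \ref{lem:eh} it has a unique fixed point. Thus \eqref{eq:dmft} has a unique solution, and by translation invariance this solution is a constant family $B_i=B^{(d)}$.

On constant families, $\Phi$ acts as $\Phi_{\rho_d}$, where
$$
\Phi_\rho(B)=\Big(\int(a(e)+\sigma(B))^{-1}d\rho(e)\Big)^{-1}-\sigma(B).
$$
The integrand is bounded and continuous in $e$, so the integrals against $\rho_d$ converge to the integral against $\gamma$. Their inverses stay bounded, because $\Phi_{\rho_d}(B)\in\KK$. Hence $\Phi_\gamma$ is well defined and is the pointwise limit of $\Phi_{\rho_d}$. It is a holomorphic map between the single-site versions of $\UU$ and $\KK$.

By Lemma \ref{lem:eh}, $\Phi_\gamma$ has a unique fixed point $B$. The same limiting argument shows that every accretive solution of \eqref{eq:single} lies in $\KK$, and so equals $B$. The map $\Phi_\gamma$ commutes with complex conjugation and with conjugation by $S\oplus S$. Therefore $B$ is real and commutes with $S\oplus S$, and so does $\Sigma=\sigma(B)$. This proves part 1. The same lemma gives
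\begin{equation}\label{eq:conv}
\|B-B^{(d)}\|\le C\|\Phi_\gamma(B)-\Phi_{\rho_d}(B)\|=o(1).
\end{equation}

We turn to part 2. By \eqref{eq:tilt} and Lemma \ref{lem:cov}, the hypothesis of part 3 of Proposition \ref{prop:dec} holds. So Lemma \ref{lem:dyson}(b) applies with $\delta=o(1)$. It gives $\|\mathcal G-(A+\bar\Sigma)^{-1}\|=o(1)$ and $\|\bar B-\Phi(\bar B)\|=o(1)$. By Lemma \ref{lem:eh} and \eqref{eq:conv}, we get $\bar B_i=B+o(1)$, and hence $\bar\Sigma_i=\Sigma+o(1)$. Part 2 follows from the resolvent identity.

Finally, put $\Sigma^{(d)}=\sigma(B^{(d)})$. Since the solution of \eqref{eq:dmft} is unique, Theorem \ref{thm:main} gives
$$
\frac1n\log\mathcal Z=\int\log\det(a(e)+\Sigma^{(d)})\,d\rho_d(e)+\log\frac{z(B^{(d)})}{\det(B^{(d)}+\Sigma^{(d)})}+o(1).
$$
The integrand is $O(1+|e|)$, and it is Lipschitz in the self-energy, uniformly in $e$. The measures $\rho_d$ have variance one. So \eqref{eq:conv} allows us to replace $(B^{(d)},\Sigma^{(d)},\rho_d)$ by $(B,\Sigma,\gamma)$.

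By Lemma \ref{lem:trotter}, the upper and lower limits of $\frac1n\log\Tr\,e^{-\beta H}$, along any choice of $N=N(d)$, lie within $C(\eps+1/L)$ of the DMFT value in part 3. These limits do not depend on $\eps$ or $L$, and the DMFT value does not depend on $N$. Hence they all coincide, which proves part 3.
\end{proof}

\end{document}
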